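\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
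\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{The subspace perturbation problem for normal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let the spectrum of a normal operator consist of two parts at distance $d$, placed arbitrarily in the complex plane. We show that
a bounded perturbation of norm less than $d/2$, normal or not, turns the corresponding spectral subspaces by a maximal angle less
than $\pi/2$. The bound on the angle depends only on the ratio of the norm to $d$, and the constant $1/2$ is optimal. A version
for relatively bounded perturbations is also obtained.

The proof couples the given operator to a hyponormal operator whose principal function is determined by the two parts of the
spectrum. The result depends on the dimension: it fails for commuting tuples of five or more self-adjoint operators.
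\end{abstract}

\maketitle

\section{Introduction and the main result}\label{sec:intro}

Let $A$ be a normal, possibly unbounded, operator on a separable complex Hilbert space $\cH$, and suppose that
\begin{equation}\label{eq:sep}
 \spec(A)=\sigma\cup\Sigma\,,\qquad d:=\dist(\sigma,\Sigma)>0\,.
\end{equation}
No further assumption is made on the position of $\sigma$ and $\Sigma$ in the plane. We write $P:=\EE_A(\sigma)$ for the spectral
projection and $P^\perp:=I-P$. The open $r$-neighbourhood of a set $\Delta\subset\C$ is denoted by $\cO_r(\Delta)$, the open disc
with centre $a$ and radius $r$ by $D_r(a)$, and the area of $\Delta$ by $\abs{\Delta}$.

Let $V$ be a bounded operator on $\cH$. By the Neumann series, every point of $\spec(A+V)$ lies within distance $\norm{V}$ of
$\spec(A)$. Hence, for
\begin{equation}\label{eq:half}
 \norm{V}<\frac d2
\end{equation}
the spectrum of $A+V$ splits into one part in $\cO_{d/2}(\sigma)$ and one in $\cO_{d/2}(\Sigma)$. The matrices
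$A=\operatorname{diag}(0,d)$ and $V=\operatorname{diag}(d/2,-d/2)$ show that the splitting can be lost at $\norm{V}=d/2$. A
projection $Q$ is attached to the first part in each of the usual situations:
\begin{equation}\label{eq:cases}
 \sigma\text{ is bounded,}\quad\text{or}\quad\Sigma\text{ is bounded,}\quad\text{or}\quad A+V\text{ is normal.}
\end{equation}
It is, respectively, the Riesz projection for the first part, the complement of the Riesz projection for the second part, or
$\EE_{A+V}(\cO_{d/2}(\sigma))$. The \emph{maximal angle} between $\Ran P$ and $\Ran Q$ is
\[
 \theta:=\arcsin\norm{P-\Pi}\,,
\]
where $\Pi$ is the orthogonal projection onto $\Ran Q$. One has $\theta<\pi/2$ if and only if $\Ran Q$ is the graph
$\{p+Xp\mid p\in\Ran P\}$ of a bounded operator $X\colon\Ran P\to\Ran P^\perp$, and then $\tan\theta=\norm{X}$, see
\cite{KMM03:2}. The subspace perturbation problem consists of two questions:
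\begin{enumerate}
 \renewcommand{\theenumi}{\roman{enumi}}
 \item What is the largest constant $c_{\mathrm{opt}}\le\frac12$ such that $\norm{V}<c_{\mathrm{opt}}\,d$ implies $\theta<\pi/2$?
 \item How can $\theta$ be bounded in this range in terms of $\norm{V}/d$ alone?
\end{enumerate}

These questions have mostly been studied for self-adjoint $A$ and $V$. If one of the two sets avoids the convex hull of the other,
the answers go back to Davis and Kahan \cite{DK70}; see \cite{BM26} for recent estimates under special dispositions. For arbitrary
subsets of the real line, Kostrykin, Makarov, and Motovilov \cite{KMM03} proved $c_{\mathrm{opt}}\ge2/(2+\pi)$. This was raised to
$0.4323\ldots$ by Makarov and Seelmann \cite{MS10}, to $0.4541\ldots$ by Albeverio and Motovilov \cite{AM13}, and to
$0.4548\ldots$ by Seelmann \cite{Seel18}. The value $\frac12$ has been conjectured in this setting, see \cite{AM13,Seel18}. The
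last two bounds are obtained by iterating the generic $\sin2\theta$ estimate
\begin{equation}\label{eq:sin2}
 \theta\le\frac12\arcsin\Bigl(\pi\frac{\norm{V}}{d}\Bigr)\,,\qquad\norm{V}\le\frac d\pi\,,
\end{equation}
along the segment from $A$ to $A+V$, see \cite{AM13,Seel14}.

Much less is known in the plane. If $A+V$ is normal, the $\sin\theta$ theorem of Bhatia, Davis, and McIntosh \cite{BDM83} gives
$\sin\theta\le c\norm{V}/(d-\norm{V})$, where $c<2.91$ by \cite{BDK89}. This yields $\theta<\pi/2$ for $\norm{V}\le d/3.91$. For
general $V$, Stewart's contraction argument \cite{Stew71}, with the same constant, covers $\norm{V}<d/(4c)$. The iteration just
mentioned does not carry over, since the segment between two normal operators need not consist of normal operators. Moreover,
the subspaces really do turn further in the plane. Example \ref{ex:torus} below shows that \eqref{eq:sin2} fails already to first
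order, and that under \eqref{eq:half} the angle can exceed $63^\circ$. In particular, no estimate that keeps $\theta$ below
$\pi/4$ can settle question (i) for normal operators.

Our main result says that \eqref{eq:half} is nevertheless sufficient.

\begin{introtheorem}\label{thm:main}
 There is an absolute constant $C$ with the following property. Let $A$ be a normal operator satisfying \eqref{eq:sep}, let $V$
 be a bounded operator with $\norm{V}<d/2$, and assume \eqref{eq:cases}. Then $\theta<\pi/2$, and
 \begin{equation}\label{eq:main}
  \tan\theta\le\max\bigl\{C\kappa,(C\kappa)^{25}\bigr\}\,,\qquad\kappa:=\frac{2\norm{V}}{d-2\norm{V}}\,.
 \end{equation}
 In particular, $c_{\mathrm{opt}}=\frac12$ for normal operators and arbitrary bounded perturbations.
\end{introtheorem}

This answers question (i) completely, with self-adjoint and unitary operators as special cases. For question (ii), the bound
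\eqref{eq:main} is finite on the whole admissible range and has the correct order as $\norm{V}/d\to0$. We do not determine the
best possible bound, and no optimality is claimed for the exponent $25$.

The second theorem has an explicit constant. It allows the gap to vary from place to place and the perturbation to be unbounded.

\begin{introtheorem}\label{thm:relative}
 Let $A$ be normal, let $\Omega\subset\C$ be a bounded open set with $\partial\Omega\cap\spec(A)=\emptyset$, and put
 $\delta(z):=\dist(z,\partial\Omega)$. Let $V\colon\Dom(A)\to\cH$ be a linear operator such that, for some $q<1$,
 \begin{equation}\label{eq:relative}
  \norm{Vf}\le q\,\norm{\delta(A)f}\quad\text{ for all }\quad f\in\Dom(A)\,.
 \end{equation}
 Then $\partial\Omega$ lies in the resolvent set of $A+V$. The range of the Riesz projection for $\spec(A+V)\cap\Omega$ is the
 graph of a bounded operator $X$ defined on $\Ran\EE_A(\Omega)$, and
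 \begin{equation}\label{eq:area}
  \norm{X}\le\frac1{\delta_1}\sqrt{\frac{\abs{\Omega}}{\pi}}\;\frac{q}{\sqrt{1-q^2}}\,,\qquad
  \delta_1:=\dist\bigl(\spec(A)\setminus\Omega,\partial\Omega\bigr)\,.
 \end{equation}
\end{introtheorem}

If $\sigma$ is bounded and \eqref{eq:half} holds, one can take $\Omega=\cO_{d/2}(\sigma)$ and $q=2\norm{V}/d$. Theorem
\ref{thm:relative} also gives the exact radius within which the perturbation series for $X$ always converges, and a solvability
criterion for Riccati equations with normal coefficients, see Corollary \ref{cor:riccati}.

The proofs use an auxiliary operator that depends only on a planar set $\Omega$. It is the adjoint of the hyponormal operator with
rank one self-commutator whose principal function is the indicator function of $\Omega$. The theory of such operators is due to
Pincus \cite{Pin68}, Carey and Pincus \cite{CP74,CP77}, and Helton and Howe \cite{HH73}. Their relation to planar domains and the
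exponential transform is the subject of \cite{GP17}. If $\Omega$ is the unit disc, the auxiliary operator is the backward shift,
and Lemma \ref{lem:lift} below becomes a form of Rota's model \cite{Rota60}. We know of no earlier use of principal functions in
the subspace perturbation problem.

Section \ref{sec:model} states the properties of the auxiliary operator and derives Theorem \ref{thm:relative} from them. In
Section \ref{sec:universal} the dependence on the area is removed, which proves Theorem \ref{thm:main}. That section ends with the
example mentioned above, which also shows that the theorem fails for commuting $N$-tuples with $N\ge5$. The auxiliary operator is
analysed in Section \ref{sec:proofModel}, and Appendix \ref{app:ineq} contains an elementary integral inequality.

\section{An auxiliary operator}\label{sec:model}

Inner products are linear in the first argument. For a bounded open set $\Omega\subset\C$, a point $a\in\C$, and $r>0$, put
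\begin{equation}\label{eq:defI}
 I_r(a):=\frac1\pi\int_{\Omega\setminus D_r(a)}\frac{\dd^2z}{\abs{z-a}^2}\,.
\end{equation}
The following theorem is proved in Section \ref{sec:proofModel}.

\begin{theorem}\label{thm:model}
 Let $\Omega\subset\C$ be non-empty, bounded, and open. There exist a separable Hilbert space $\cK$, a bounded operator $S$ on
 $\cK$, a vector $\xi\in\cK$ with $\norm{\xi}^2=\abs{\Omega}/\pi$, and a holomorphic function $k\colon\Omega\to\cK$ with
 \[
  Sk(z)=zk(z)\,,\qquad\langle k(z),\xi\rangle=1\,,
 \]
 such that the following statements hold for all $h\in\cK$.
 \begin{enumerate}
  \renewcommand{\theenumi}{\alph{enumi}}
  \item If $D_r(a)\subset\Omega$, then
  \[
   r^2\norm{h}^2\le\norm{(S-a)h}^2+\abs{\langle h,\xi\rangle}^2\quad\text{ and }\quad
   \norm{k(a)}=r^{-1}e^{-I_r(a)/2}\,.
  \]
  \item If $D_r(a)\cap\Omega=\emptyset$, then
  \[
   r\norm{h}\le\norm{(S-a)h}\quad\text{ and }\quad\abs{\langle h,\xi\rangle}\le e^{I_r(a)/2}\norm{(S-a)h}\,.
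  \]
 \end{enumerate}
\end{theorem}

Thus $S-a$ is bounded below by the distance from $a$ to $\partial\Omega$, on both sides of the boundary, except for one direction
when $a\in\Omega$. What matters is that this direction can be removed by the same functional $\langle\cdot,\xi\rangle$ for every
$a$.

By the spectral theorem we may assume that $\cH=L^2(Y,\mu)$ and that $A$ is multiplication by a function
$\alpha\colon Y\to\spec(A)$. Then $\cH\otimes\cK=L^2(Y,\mu;\cK)$. For $\psi$ in this space we write $V\psi$ for $(V\otimes I)\psi$.
The next lemma lifts each vector of a perturbed spectral subspace to $\cH\otimes\cK$.

\begin{lemma}\label{lem:lift}
 Let $B=A+V$ be defined on $\Dom(A)$, where $V$ is $A$-bounded. Let $\Gamma$ be a cycle in $\Omega\setminus\spec(B)$ whose winding
 number vanishes outside $\Omega$, and let $u\in\cH$ satisfy $u=\frac1{2\pi i}\int_\Gamma(z-B)^{-1}u\,\dd z$. Then
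 \[
  \psi:=\frac1{2\pi i}\int_\Gamma(z-B)^{-1}u\otimes k(z)\,\dd z
 \]
 belongs to $\Dom(A\otimes I)$, and for almost every $y\in Y$ one has
 \begin{equation}\label{eq:lift}
  \langle\psi(y),\xi\rangle=u(y)\,,\qquad\bigl(S-\alpha(y)\bigr)\psi(y)=(V\psi)(y)\,.
 \end{equation}
\end{lemma}

\begin{proof}
 The integrand is continuous in the graph norm of $A\otimes I$. The first identity follows from $\langle k(z),\xi\rangle=1$. Since
 $B(z-B)^{-1}u=z(z-B)^{-1}u-u$ and $zk(z)=Sk(z)$, we have
 \[
  (B\otimes I)\psi=(I\otimes S)\psi-u\otimes\frac1{2\pi i}\int_\Gamma k(z)\,\dd z\,.
 \]
 The last integral vanishes by Cauchy's theorem. This is the second identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
 Put $P:=\EE_A(\Omega)$ and choose $q'\in(q,1)$. The function $\delta$ has a positive lower bound on $\spec(A)$. Hence there is
 $\eta>0$ such that
 \[
  \abs{a-z}\ge\delta(a)-\delta(z)\ge q'\delta(a)\quad\text{ whenever }\quad a\in\spec(A),\ \delta(z)<\eta\,.
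 \]
 For such $z$ one has $\norm{V(A-z)^{-1}}\le q/q'<1$, so that $z\notin\spec(A+tV)$ for $0\le t\le1$. Fix a cycle $\Gamma$ in
 $\{z\in\Omega\mid\delta(z)<\eta\}$ with winding number $1$ on $\{z\in\Omega\mid\delta(z)\ge\eta\}$ and $0$ outside $\Omega$. The
 Riesz projections $Q_t$ of $A+tV$ defined by $\Gamma$ depend norm continuously on $t$, and $Q_0=P$.

 Let $u\in\Ran Q_1$, and let $\psi$ be as in Lemma \ref{lem:lift}. We abbreviate $(\delta(A)\otimes I)\psi$ by $\delta\psi$.
 Expansion in an orthonormal basis of $\cK$ shows that \eqref{eq:relative} implies $\norm{V\psi}\le q\norm{\delta\psi}$. Now apply
 Theorem \ref{thm:model} with $a=\alpha(y)$, $r=\delta(a)$, and $h=\psi(y)$. In view of \eqref{eq:lift}, this gives
 \begin{equation}\label{eq:pointwise}
  \delta(\alpha(y))^2\norm{\psi(y)}^2\le
  \begin{cases}
   \norm{(V\psi)(y)}^2+\abs{u(y)}^2&\text{ if }\alpha(y)\in\Omega\,,\\
   \norm{(V\psi)(y)}^2&\text{ if }\alpha(y)\notin\Omega\,.
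  \end{cases}
 \end{equation}
 Integration over $Y$ yields $\norm{\delta\psi}^2\le q^2\norm{\delta\psi}^2+\norm{Pu}^2$, that is,
 \[
  \norm{\delta\psi}\le(1-q^2)^{-1/2}\norm{Pu}\,.
 \]
 Where $\alpha(y)\notin\Omega$, we have $\abs{u(y)}\le\norm{\xi}\norm{\psi(y)}\le\delta_1^{-1}\norm{\xi}\norm{(V\psi)(y)}$ by
 \eqref{eq:pointwise}. Therefore
 \begin{equation}\label{eq:cone}
  \norm{P^\perp u}\le\frac{\norm{\xi}}{\delta_1}\,q\,\norm{\delta\psi}
  \le\frac{\norm{\xi}}{\delta_1}\,\frac{q}{\sqrt{1-q^2}}\,\norm{Pu}\,.
 \end{equation}

 It remains to show that $P$ maps $\Ran Q_1$ onto $\Ran P$. Estimate \eqref{eq:cone} applies equally to $tV$, so $P$ is bounded
 below on $\Ran Q_t$ for every $t\in[0,1]$. By \cite[Section I.4.6]{Kato66} there is a norm continuous family of invertible
 operators $W_t$ with $W_0=I$ and $W_t\Ran P=\Ran Q_t$. The operators $PW_t|_{\Ran P}$ form a continuous family, each is bounded
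 below, and the first is the identity. By the stability of the index they are all surjective. Thus $\Ran Q_1$ is a graph over
 $\Ran P$, and \eqref{eq:area} follows from \eqref{eq:cone} and $\norm{\xi}^2=\abs{\Omega}/\pi$.
\end{proof}

\begin{corollary}\label{cor:riccati}
 Let $A_0$ and $A_1$ be bounded normal operators on $\cH_0$ and $\cH_1$ whose spectra are at distance $d>0$, and put
 $A:=A_0\oplus A_1$ and $\sigma:=\spec(A_0)$.
 \begin{enumerate}
  \renewcommand{\theenumi}{\alph{enumi}}
  \item For every bounded $V\neq0$, the graph operator $X(\lambda)$ belonging to $A+\lambda V$ is holomorphic in the disc
  $\abs{\lambda}<d/(2\norm{V})$. Hence its perturbation series converges there.
  \item If $V_{01}\colon\cH_1\to\cH_0$ and $V_{10}\colon\cH_0\to\cH_1$ satisfy $\norm{V_{01}}\norm{V_{10}}<d^2/4$, then the
  equation
  \[
   XA_0-A_1X+XV_{01}X=V_{10}
  \]
  has a bounded solution.
 \end{enumerate}
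\end{corollary}

\begin{proof}
 The Riesz projection $Q(\lambda)$ is holomorphic in the disc. Near a point $\lambda_0$, the operator
 $W(\lambda):=Q(\lambda)|_{\Ran Q(\lambda_0)}$ is an isomorphism onto $\Ran Q(\lambda)$, and
 $X(\lambda)=P^\perp W(\lambda)(PW(\lambda))^{-1}$. This proves (a).

 For (b), choose $s>0$ such that $sV_{01}$ and $s^{-1}V_{10}$ both have norm less than $d/2$, and let $V$ be the off-diagonal
 operator matrix with these entries. If $X_s$ is the graph operator for $A+V$, the invariance of its graph says that $sX_s$ solves
 the equation.
\end{proof}

The radius in (a) cannot be enlarged: for $A=\operatorname{diag}(0,d)$ and $V=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$
there are branch points at $\lambda=\pm id/2$. For self-adjoint $A_0$ and $A_1$, statement (b) was obtained in \cite{AMS09} with
$d^2/\pi^2$ in place of $d^2/4$.

\section{The universal bound}\label{sec:universal}

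We first prove a weighted estimate for $X$ that does not involve the area. The weights vary more slowly than the first power of
the distance, and this allows us to remove them by means of the Riccati equation. After scaling, the setting is as follows.

\begin{hypothesis}\label{hyp}
 The operator $A$ is normal with $\spec(A)=\sigma\cup\Sigma$, where $\sigma$ is compact and non-empty and
 $\dist(\sigma,\Sigma)\ge2$. Moreover, $v:=\norm{V}<1$ and $\kappa:=v/(1-v)$. The parts of $A$ in $\Ran P$ and $\Ran P^\perp$ are
 denoted by $A_0$ and $A_1$.
\end{hypothesis}

Theorem \ref{thm:relative}, applied to $\cO_1(\sigma)$, shows that $\Ran Q$ is the graph of a bounded operator $X$. To estimate it,
we apply Theorem \ref{thm:model} to a larger set. Fix $a_0\in\sigma$ and put
\begin{equation}\label{eq:Omega}
 \Omega:=\cO_1(\sigma)\cup\{z\in D\mid\dist(z,\sigma)>3\}\,,\qquad D:=D_{3\diam\sigma+4}(a_0)\,.
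\end{equation}
The second piece ensures that $\Omega$ fills a fixed proportion of every large disc in $D$. It may meet $\Sigma$. For this reason
we work in the closed linear span $\cK_0$ of the vectors $k(z)$ with $z\in\cO_1(\sigma)$.

\begin{lemma}\label{lem:maximum}
 Put $C_0:=e^8$. For $a\in\sigma$, $b\in\Sigma$, and $h\in\cK_0$ one has
 \[
  \norm{h}\le\norm{(S-b)h}\quad\text{ and }\quad
  \norm{k(a)}\,\abs{\langle h,\xi\rangle}\le C_0\abs{a-b}^{24/25}\norm{(S-b)h}\,.
 \]
\end{lemma}

\begin{proof}
 Let $G:=\{b\in\C\mid\dist(b,\sigma)\ge2\}\supset\Sigma$. Given a finite sum $g=\sum c_jk(z_j)$ with $z_j\in\cO_1(\sigma)$, put
 \[
  h_b:=\sum_j\frac{c_j}{z_j-b}\,k(z_j)\,,\qquad b\in G\,,
 \]
 so that $(S-b)h_b=g$. If $b\in\partial G$, then $\dist(b,\sigma)=2$ and $D_1(b)\cap\Omega=\emptyset$. Also, $D_1(a)\subset\Omega$.
 Theorem \ref{thm:model} with $r=1$ and Lemma \ref{lem:app} therefore give $\norm{h_b}\le\norm{g}$ and
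 \[
  \norm{k(a)}\,\abs{\langle h_b,\xi\rangle}\le e^{(I_1(b)-I_1(a))/2}\norm{g}\le C_0\abs{a-b}^{24/25}\norm{g}\,.
 \]
 The functions $b\mapsto\norm{h_b}$ and $b\mapsto\abs{a-b}^{-24/25}\abs{\langle h_b,\xi\rangle}$ are continuous on $G$, subharmonic
 in its interior, and tend to zero at infinity. By the maximum principle, the two bounds hold for all $b\in G$. For fixed $b$, the
 vectors $h_b$ run through a dense subspace of $\cK_0$ as $g$ varies. The claim follows.
\end{proof}

\begin{lemma}\label{lem:local}
 Assume Hypothesis \ref{hyp}. If $\Delta,\Delta'\subset\C$ are Borel sets with $\diam(\Delta\cup\Delta')\le L$, then
 \[
  \norm{\EE_{A_1}(\Delta)X\EE_{A_0}(\Delta')}\le C_0\,\kappa\,L^{24/25}\,.
 \]
\end{lemma}

\begin{proof}
 Define positive Borel functions on $\sigma$ and $\Sigma$ by
 \[
  m(a):=\norm{k(a)}\,,\qquad\ell(b):=C_0\inf_{a\in\sigma}\frac{\abs{a-b}^{24/25}}{m(a)}\,.
 \]
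 The function $m$ is continuous on the compact set $\sigma$. Hence $m(A_0)$ is bounded and boundedly invertible, and $1/\ell$ is
 bounded.

 Let $p\in\Ran P$ and $u:=p+Xp$. Form $\psi$ as in Lemma \ref{lem:lift} with a cycle $\Gamma$ in $\cO_1(\sigma)$ that defines $Q$.
 Then $\psi$ takes its values in $\cK_0$. Put $\psi_0(y):=p(y)k(\alpha(y))$ if $\alpha(y)\in\sigma$, and $\psi_0(y):=0$ otherwise.
 We claim that
 \[
  \norm{\psi(y)-\psi_0(y)}\le\norm{(V\psi)(y)}\quad\text{ almost everywhere.}
 \]
 If $\alpha(y)\in\Sigma$, this follows from \eqref{eq:lift} and Lemma \ref{lem:maximum}. If $\alpha(y)\in\sigma$, then by
 \eqref{eq:lift} the vector $\psi(y)-\psi_0(y)$ is orthogonal to $\xi$ and is mapped to $(V\psi)(y)$ by $S-\alpha(y)$, so Theorem
 \ref{thm:model}\,(a) applies. Consequently $\norm{\psi-\psi_0}\le v\norm{\psi}$, and
 \[
  \norm{\psi}\le\frac{\norm{\psi_0}}{1-v}=\frac{\norm{m(A_0)p}}{1-v}\,.
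 \]
 The second inequality of Lemma \ref{lem:maximum} gives $\abs{u(y)}\le\ell(\alpha(y))\norm{(V\psi)(y)}$ where
 $\alpha(y)\in\Sigma$. Hence
 \[
  \norm{\ell(A_1)^{-1}Xp}\le v\norm{\psi}\le\kappa\norm{m(A_0)p}\,,
 \]
 that is, $\norm{\ell(A_1)^{-1}Xm(A_0)^{-1}}\le\kappa$. It remains to note that $\ell(b)m(a)\le C_0L^{24/25}$ for
 $b\in\Delta\cap\Sigma$ and $a\in\Delta'\cap\sigma$.
\end{proof}

For the parts of $X$ that connect distant points of the spectrum, we use a result from \cite{BDM83,BDK89}, see also \cite{BR97}.
Write $t\cdot N:=t_1\operatorname{Re}N+t_2\operatorname{Im}N$ for $t\in\R^2$ and normal $N$. For each $R>0$ there is
$f_R\in L^1(\R^2)$ with $\norm{f_R}_1\le3/R$ and the following property. If $N_0$ and $N_1$ are bounded normal operators whose
spectra are at distance at least $R$, then the unique solution $X'$ of $N_1X'-X'N_0=Z$ is
\begin{equation}\label{eq:BDM}
 X'=\int_{\R^2}e^{-it\cdot N_1}Ze^{it\cdot N_0}f_R(t)\,\dd t\,.
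\end{equation}

\begin{proposition}\label{prop:universal}
 There is an absolute constant $C$ such that Hypothesis \ref{hyp} implies $\norm{X}\le\max\{C\kappa,(C\kappa)^{25}\}$.
\end{proposition}

\begin{proof}
 Put $x:=\norm{X}$. The graph of $X$ is contained in $\Dom(A)$ and is invariant under $A+V$. Therefore
 $(P^\perp-XP)(A+V)(p+Xp)=0$ for $p\in\Ran P$. This is the Riccati equation
 \[
  Z:=A_1X-XA_0=-(P^\perp-XP)V(I+X)\,,
 \]
 and it shows that $\norm{Z}\le v(1+x^2)$.

 Fix $R>0$ and define $X'$ by the strongly convergent integral \eqref{eq:BDM} with $N_j=A_j$. Then $\norm{X'}\le3v(1+x^2)/R$.
 Partition the plane into a grid of half-open squares of side $R$. If two squares $\Delta$ and $\Delta'$ have disjoint closures,
 they are at distance at least $R$. In this case $\EE_{A_1}(\Delta)(X-X')\EE_{A_0}(\Delta')=0$, because the compressions of $X$ and
 $X'$ solve the same uniquely solvable equation.

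 Thus $X-X'$ is a sum of nine operators, one for each relative position of two squares that touch or coincide. Each of them is an
 orthogonal direct sum of blocks $\EE_{A_1}(\Delta)(X-X')\EE_{A_0}(\Delta')$ with $\diam(\Delta\cup\Delta')\le3R$. By Lemma
 \ref{lem:local},
 \[
  x\le\norm{X'}+9\bigl(C_0\kappa(3R)^{24/25}+\norm{X'}\bigr)\le27C_0\,\kappa R^{24/25}+\frac{30v(1+x^2)}{R}\,.
 \]
 If $x\le1$, the choice $R=1$ gives $x\le(27C_0+60)\kappa$. If $x>1$, take $R=120x$. The last term is then at most $x/2$, so that
 $x^{1/25}\le6480\,C_0\kappa$. Hence $C=6480\,C_0$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 We may assume that $d=2$. For $0\le v<1$, let $F(v)$ be the bound in Proposition \ref{prop:universal}. It is continuous and
 increasing in $v$. If $\sigma$ is bounded, that proposition is the assertion.

 If $\Sigma$ is bounded, we apply the proposition to $A^*$, $V^*$, and the complex conjugate of $\Sigma$. It shows that
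 $\Ran(I-Q^*)$ is the graph of an operator $\tilde X\colon\Ran P^\perp\to\Ran P$ with $\norm{\tilde X}\le F(\norm{V})$. The
 orthogonal complement of this graph is $\Ran Q$, and it is the graph of $-\tilde X^*$.

 Finally, let $B=A+V$ be normal, and put $v:=\norm{V}$. Fix $R>0$, and let $\cM$ be the range of
 $\EE_B(\cO_1(\sigma)\cap D_R(0))$. The operator $B|_{\cM}$ is bounded, and its spectrum lies within distance $v$ of $\sigma$. For
 large $L$ put $E:=\EE_A(D_L(0))$, $A_L:=A|_{\Ran E}$, and $\varepsilon:=(R+v)/L$. For $u\in\cM$ one has
 $\norm{Au}\le(R+v)\norm{u}$ and hence $\norm{Eu}\ge(1-\varepsilon)\norm{u}$. Define an operator $V_L$ on $\Ran E$ by
 \[
  V_LEu:=EVu\quad\text{ for }u\in\cM\,,\qquad V_L:=0\quad\text{ on }\Ran E\ominus E\cM\,.
 \]
 Then $\norm{V_L}\le v/(1-\varepsilon)<1$ for large $L$, and $(A_L+V_L)Eu=EBu$ for $u\in\cM$. Thus $E\cM$ is invariant under
 $A_L+V_L$, and the restriction to it is similar to $B|_{\cM}$. The spectrum of this restriction does not meet $\cO_1(\Sigma)$, so
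 the Riesz projection of $A_L+V_L$ for $\cO_1(\Sigma)$ vanishes on $E\cM$. Proposition \ref{prop:universal}, applied to the bounded
 operator $A_L$, now gives
 \[
  \norm{P^\perp Eu}\le F\Bigl(\frac{v}{1-\varepsilon}\Bigr)\norm{PEu}\,,\qquad u\in\cM\,.
 \]
 Letting $L\to\infty$ and then $R\to\infty$, we obtain $\norm{P^\perp u}\le F(v)\norm{Pu}$ for all $u\in\Ran Q$. Hence
 $\norm{P^\perp Q}\le\sin(\arctan F(v))$. Interchanging $\sigma$ and $\Sigma$ gives the same bound for $\norm{P(I-Q)}$. Since $Q$
 is orthogonal, $\norm{P-Q}$ is the larger of these two norms, and \eqref{eq:main} follows.
\end{proof}

We conclude this section by showing how the problem depends on the dimension of the space containing the spectrum.

\begin{example}\label{ex:torus}
 Let $\cH=L^2([-\pi,\pi]^N)\oplus L^2([-\pi,\pi]^N)$. For $j=1,\dots,N$ let $H_j=-i\partial_j$, with periodic boundary conditions
 on the first summand and antiperiodic ones on the second. These self-adjoint operators commute. Their joint spectrum consists of
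 $\sigma=\Z^N$ and $\Sigma=\Z^N+(\frac12,\dots,\frac12)$, so that $d=\sqrt N/2$, and $P$ is the projection onto the first summand.

 For $0<v\le\frac12$ put
 \[
  \varphi(t):=v\bigl(\pi-\max_j\abs{t_j}\bigr)\,,\qquad J:=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad U:=e^{\varphi J}\,.
 \]
 The unitary matrix function $U$ is Lipschitz and equals the identity on the boundary of the cube. Hence $UH_jU^*=H_j+V_j$ with
 $V_j=i(\partial_j\varphi)J$, and $\sum_jV_j^2=v^2I$. The perturbed tuple has the same joint spectrum, and its spectral projection
 for $\sigma$ is $Q=UPU^*$. Therefore
 \[
  \theta=\max\varphi=\pi v=\frac{\pi\sqrt N}{2}\,\frac vd\,.
 \]

 For $N=2$, the operators $A=H_1+iH_2$ and $A+V$ with $V=V_1+iV_2$ are normal, and $\norm{V}=v$. Here
 $\theta=\frac{\pi}{\sqrt2}\norm{V}/d$. This violates \eqref{eq:sin2} for small $v$, and $\theta$ tends to
 $\pi/\sqrt8\approx63.6^\circ$ as $\norm{V}\to d/2$.

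 For $N\ge5$, the choice $v=\frac12$ gives $\norm{\sum_jV_j^2}^{1/2}<d/2$ and $\theta=\pi/2$. So the analogue of Theorem
 \ref{thm:main} for commuting $N$-tuples is false in these dimensions.
\end{example}

\section{Proof of Theorem \ref{thm:model}}\label{sec:proofModel}

We rely on the existence theorem for hyponormal operators with prescribed principal function, together with the trace formula of
Helton--Howe and Carey--Pincus, in the following form.

\begin{theorem}[\cite{Pin68,CP74,HH73,CP77}; see also \cite{MP89,GP17}]\label{thm:pincus}
 Let $g\colon\C\to[0,1]$ be measurable with compact support. There exist a bounded operator $T$ on a separable Hilbert space $\cK$
 and a vector $\xi\in\cK$ such that $T^*T-TT^*=\langle\cdot,\xi\rangle\xi$ and
 \begin{equation}\label{eq:trace}
  \tr\bigl[p_1(T,T^*),p_2(T,T^*)\bigr]
  =\frac1\pi\int_\C\bigl(\bar\partial p_1\,\partial p_2-\partial p_1\,\bar\partial p_2\bigr)\,g\,\dd^2z
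 \end{equation}
 for all polynomials $p_1,p_2$ in $z$ and $\bar z$, regardless of the order in which $T$ and $T^*$ are substituted.
\end{theorem}

Let $g$ be the indicator function of $\{\bar z\mid z\in\Omega\}$, and put $S:=T^*$. The largest reducing subspace on which $T$ is
normal is orthogonal to $\xi$ and does not contribute to \eqref{eq:trace}. We discard it, so that
\begin{equation}\label{eq:pure}
 S\text{ is not normal on any non-zero reducing subspace.}
\end{equation}
Taking $p_1=\bar z$ and $p_2=z$ in \eqref{eq:trace} gives $\norm{\xi}^2=\abs{\Omega}/\pi$. For fixed $a\in\C$ put
\[
 K:=(S-a)^*(S-a)\,,\qquad K':=(S-a)(S-a)^*=K+\langle\cdot,\xi\rangle\xi\,.
\]
The next lemma is the polar form of the principal function, cf.\ \cite{CP77}. We include its short derivation.

\begin{lemma}\label{lem:det}
 For $\lambda\in\C\setminus[0,\infty)$ put
 \[
  \Phi(\lambda):=\exp\biggl(\frac1\pi\int_\Omega\frac{\dd^2z}{\abs{z-a}^2-\lambda}\biggr).
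 \]
 Then
 \begin{equation}\label{eq:det}
  \langle(K-\lambda)^{-1}\xi,\xi\rangle=\Phi(\lambda)-1\,,\qquad
  \langle(K'-\lambda)^{-1}\xi,\xi\rangle=1-\frac1{\Phi(\lambda)}\,.
 \end{equation}
\end{lemma}

\begin{proof}
 For $n\ge1$ one has $(K')^n-K^n=[S-a,K^{n-1}(S-a)^*]$. Apply \eqref{eq:trace} with $p_1=\bar w$ and $p_2=\abs{w}^{2n-2}w$, where
 $w=z-\bar a$. This gives
 \[
  \tr\bigl((K')^n-K^n\bigr)=\frac n\pi\int_\Omega\abs{z-a}^{2n-2}\,\dd^2z\,.
 \]
 For large $\abs{\lambda}$, the perturbation determinant therefore satisfies
 \[
  \log\det\bigl((K'-\lambda)(K-\lambda)^{-1}\bigr)=-\sum_{n=1}^\infty\frac{\tr((K')^n-K^n)}{n\lambda^n}
  =\frac1\pi\int_\Omega\frac{\dd^2z}{\abs{z-a}^2-\lambda}\,.
 \]
 As $K'-K$ has rank one, this determinant equals $1+\langle(K-\lambda)^{-1}\xi,\xi\rangle$, and its reciprocal equals
 $1-\langle(K'-\lambda)^{-1}\xi,\xi\rangle$. Analytic continuation completes the proof.
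\end{proof}

\begin{lemma}\label{lem:gap}
 Suppose that $D_r(a)$ is either contained in $\Omega$ or disjoint from $\Omega$. Then $K'\ge r^2$, and $K$ has no spectrum in
 $(0,r^2)$. In the first case, $\Ker K$ is one-dimensional, and the projection of $\xi$ onto it has squared norm
 $r^2e^{I_r(a)}$. In the second case, $\Ker K=\{0\}$ and $\langle K^{-1}\xi,\xi\rangle=e^{I_r(a)}-1$.
\end{lemma}

\begin{proof}
 Let $\nu$ and $\nu'$ be the scalar spectral measures of $K$ and $K'$ associated with $\xi$. The function
 \[
  \Psi(\lambda):=\exp\biggl(\frac1\pi\int_{\Omega\setminus D_r(a)}\frac{\dd^2z}{\abs{z-a}^2-\lambda}\biggr)
 \]
 is holomorphic and non-zero off $[r^2,\infty)$, it is real for $\lambda<r^2$, and $\Psi(0)=e^{I_r(a)}$. Integration over $D_r(a)$
 in polar coordinates shows that
 \[
  \Phi(\lambda)=\frac{\lambda-r^2}{\lambda}\,\Psi(\lambda)\quad\text{ in the first case,}\qquad
  \Phi(\lambda)=\Psi(\lambda)\quad\text{ in the second.}
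 \]
 By \eqref{eq:det} and the Stieltjes inversion formula, both $\nu$ and $\nu'$ vanish on the interval $\Lambda:=(0,r^2)$. Moreover,
 $\nu(\{0\})$ equals $r^2e^{I_r(a)}$ in the first case and $0$ in the second.

 The cyclic subspaces generated by $\xi$ under $K$ and under $K'$ coincide, and $K=K'$ on their orthogonal complement. The ranges
 of $\EE_K(\Lambda)$ and $\EE_{K'}(\Lambda)$ lie in this complement, so the two projections are equal. Denote them by $E$. From
 $(S-a)K=K'(S-a)$ we get $(S-a)E=E(S-a)$. Thus $\Ran E$ reduces $S$, and $S$ is normal on it because $E\xi=0$. By \eqref{eq:pure},
 $E=0$.

 If $K'h=0$, then also $Kh=0$, since $0\le K\le K'$. In this case $Sh=ah$ and $S^*h=\bar ah$, so $h=0$ by \eqref{eq:pure}. We
 conclude that $K'\ge r^2$.

 Finally, $\Ker K\cap\{\xi\}^\perp\subset\Ker K'=\{0\}$, while $\nu(\{0\})$ is the squared norm of the projection of $\xi$ onto
 $\Ker K$. This gives the statements on $\Ker K$. The last formula is \eqref{eq:det} at $\lambda=0$.
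\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
 Let $D_r(a)\cap\Omega=\emptyset$. Then $K\ge r^2$ by Lemma \ref{lem:gap}, which is the first inequality in (b). The second one
 follows from
 \[
  \abs{\langle h,\xi\rangle}^2\le\langle K^{-1}\xi,\xi\rangle\langle Kh,h\rangle\le e^{I_r(a)}\norm{(S-a)h}^2\,.
 \]

 Now let $D_r(a)\subset\Omega$. The inequality in (a) is the statement $K'\ge r^2$. By Lemma \ref{lem:gap} there is exactly one
 vector $k(a)\in\Ker(S-a)$ with $\langle k(a),\xi\rangle=1$. The projection of $\xi$ onto $\Ker(S-a)$ has norm $1/\norm{k(a)}$,
 which gives the formula for $\norm{k(a)}$.

 Since $K'$ is invertible, $S-a$ is surjective. Hence, for every $a\in\Omega$, the operator
 \[
  \cK\ni h\mapsto\bigl((S-a)h,\langle h,\xi\rangle\bigr)\in\cK\oplus\C
 \]
 is bijective. It depends holomorphically on $a$, and $k(a)$ is the preimage of $(0,1)$. So $k$ is holomorphic.
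\end{proof}

\appendix

\section{Proof of an integral inequality}\label{app:ineq}

\begin{lemma}\label{lem:app}
 Let $\sigma\subset\C$ be compact, and let $\Omega$ be given by \eqref{eq:Omega}. If $a\in\sigma$ and $\dist(b,\sigma)=2$, then
 \[
  I_1(b)-I_1(a)\le\frac{48}{25}\log\abs{a-b}+16\,.
 \]
\end{lemma}

\begin{proof}
 Put $r:=\abs{a-b}$. Then $2\le r\le\diam\sigma+2$, and hence $D_{2r}(a)\subset D$.

 Every disc $D_5(w)\subset D$ contains a unit disc that lies in $\Omega$. Indeed, if $\dist(w,\sigma)\le4$, we take the unit disc
 around a point of $\sigma$ nearest to $w$, and otherwise we take $D_1(w)$. Let $M(s):=\abs{\Omega\cap D_s(a)}$. For
 $5\le s\le2r$, Fubini's theorem gives
 \[
  25\pi M(s)\ge\int_{D_{s-5}(a)}\abs{\Omega\cap D_5(w)}\,\dd^2w\ge\pi^2(s-5)^2\,.
 \]
 Thus $M(s)\ge\pi(s^2-10s)/25$ for all $0<s\le2r$.

 We split both integrals \eqref{eq:defI} at the circle $\abs{z-a}=2r$. Integration by parts and $M(1)=\pi$ show that the inner part
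 of $I_1(a)$ is
 \[
  \frac1\pi\int_1^{2r}\frac{\dd M(s)}{s^2}\ge-1+\frac2\pi\int_1^{2r}\frac{M(s)}{s^3}\,\dd s\ge\frac2{25}\log r-2\,.
 \]
 The inner part of $I_1(b)$ is an integral over a subset of $\{1\le\abs{z-b}<3r\}$, so it is at most $2\log(3r)$. For
 $\abs{z-a}\ge2r$ one has
 \[
  \biggl|\frac1{\abs{z-b}^2}-\frac1{\abs{z-a}^2}\biggr|\le\frac{10\,r}{\abs{z-a}^3}\,,
 \]
 and so the outer parts differ by at most $10$. The claim follows, since $2\log3+12<16$.
\end{proof}

\end{document}
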